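# Maximum robust flow is EXP-complete and has no k^{1−ε}-approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Maximum Robust Flow, a planner routes flow on s–t paths and an adversary then deletes k arcs. The planner maximizes the flow on the surviving paths. The best known approximation ratio is about k/4, and even a polynomial-time approximation scheme had not been ruled out. We prove that for every ε > 0 it is NP-hard to approximate the problem within k^{1−ε}, or within |A|^{1−ε}, where A is the arc set. The known algorithm therefore has the optimal exponent. We also prove that the exact problem is EXP-complete, so it unconditionally has no polynomial-time algorithm. Both results hold in acyclic networks with two polynomially bounded capacity values.

## 1. Introduction

An instance of **Maximum Robust Flow** (MRF) consists of a digraph with arc set A, capacities u, a source s, a sink t, and an integer k. Parallel arcs are allowed; they can be removed by subdivision. A *flow* x assigns nonnegative values x_P to the s–t paths, with total at most u_a on each arc a. An *attack* is a set S of at most k arcs. Put

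$$
\mathrm{val}(x,S)=\sum_{P:\,P\cap S=\emptyset}x_P,\qquad
\mathrm{rob}(x)=\min_{|S|\le k}\mathrm{val}(x,S),\qquad
\mathrm{OPT}=\max_x \mathrm{rob}(x).
$$

This is the basic model of path flows under arc failures [1, 3]. OPT is also the value of path-based *randomized network interdiction*, in which the adversary first commits to a distribution over attacks [2].

### Previous results

- Aneja, Chandrasekaran and Nair [1] solved the case k = 1 in polynomial time.
- Bertsimas, Nasrabadi and Orlin [2], analyzing a linear program of Bertsimas, Nasrabadi and Stiller [3], obtained the approximation ratio 1 + ⌊k/2⌋⌈k/2⌉/(k+1). This is the best ratio known.
- Disser and Matuschke [5] proved strong NP-hardness when k is part of the input. For *integral* flows they ruled out ratios below 3/2.
- Matuschke [11] proved NP-hardness for every fixed k ≥ 2. For k in the input he proved P^{NP[log]}-hardness, and Σ₂^P-hardness of the integral version. He notes that no hardness of approximation is known for MRF beyond the exclusion of an FPTAS.

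Matuschke, McCormick, Oriolo, Peis and Skutella [12] introduced a tractable alternative to this model. They closed by asking for either a better approximation factor or a strong inapproximability result for MRF itself. Disser and Matuschke [5] asked whether the ratio O(k) can be improved to a constant.

### New results

Call an instance *elementary* if its digraph is acyclic and all capacities lie in {1, U}, where U is an integer given in unary.

**Theorem 1.** For every fixed ε ∈ (0,1), it is NP-hard to approximate MRF within a factor |A|^{1−ε}, and hence within k^{1−ε}, even on elementary instances. This holds for estimating OPT and for finding a flow, given as a list of paths and values. It also holds for integral flows.

**Theorem 2.** Given an MRF instance and an integer B, deciding whether OPT ≥ B is EXP-complete under polynomial-time many-one reductions, even on elementary instances.

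**Corollary 3.** There is a constant c > 0 such that the following hold, without any complexity assumption.

1. No deterministic algorithm decides OPT ≥ B in time O(2^{n^c}), where n is the input length.
2. For infinitely many n there is an instance of length n in which every optimal flow uses at least 2^{n^c} paths.

Theorem 1 answers the questions from [12] and [5] quoted above. Theorem 2 determines the exact complexity of MRF. In particular, MRF is not in PSPACE unless PSPACE = EXP. By [2], both theorems also apply to the value of path-based randomized network interdiction.

### Techniques and credit

Matuschke [11] used paths that encode independent sets, and shared flow that discourages the joint deletion of two arcs. Encoding cliques in an interdiction budget goes back to Wood [13], and forcing the adversary with large flows appears in [5]. Step 1 of Section 3.1 is a succinct version of the P-hardness of linear programming [6]; compare the EXP-completeness of succinct zero-sum games [8].

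The main new tool for Theorem 1 is a hierarchy of lossless expanders, which prevents the adversary from profiting by combining attacks. For Theorem 2, the new steps are an embedding of succinct sparse covering programs into path–attack disjointness, and a family of attacks that forces the planner to respect this embedding.

Sections 2 and 3 are independent and have separate notation.

## 2. Proof of Theorem 1

We reduce from graph coloring. The network contains many *selectors*, and the adversary cannot afford to disconnect all of them. If it spares one selector, its natural attack tests whether each flow path encodes independent sets containing the vertices named by that selector. The planner can pass these tests often only if the graph has small fractional chromatic number.

The difficulty is that the adversary may spare a set J of selectors. The cuts needed for different selectors then overlap, and the saved budget can be spent on destroying the remaining flow. An expander keeps the overlap small while |J| is below a given scale. We use one expander for each scale, with multiplicities that outweigh all savings at smaller scales.

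### 2.1 Two known results

**Fact A** (Zuckerman [14], derandomizing Feige and Kilian [7]). For every δ > 0, it is NP-hard to distinguish N-vertex graphs G with χ(G) ≤ N^δ from those with χ(G) ≥ N^{1−δ}.

Fix an integer T ≥ 9/ε and apply Fact A with δ = 1/(2T). The fractional chromatic number satisfies χ_f ≥ χ/(1 + ln N) [10]. By LP duality, some probability distribution on the vertices gives every independent set mass at most 1/χ_f. Hence it is NP-hard to distinguish the following cases for a graph G = (V,E) with sufficiently large N = |V|.

- **YES:** χ(G) ≤ N^{1/T}.
- **NO:** there is a probability distribution π on V with π(I) ≤ N^{1/T−1} for every independent set I.

**Fact B** (Guruswami, Umans and Vadhan [9, Theorem 3.3]). Let Q be a prime power, let h ≥ 2 and ℓ ≥ 1 be integers, and let Φ be an irreducible polynomial of degree T over 𝔽_Q. For a polynomial f of degree less than T, put f_j = f^{h^j} mod Φ and

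$$
\Gamma_\ell(f)=\{(y,f_0(y),\dots,f_{\ell-1}(y)) : y\in\mathbb F_Q\}\subseteq \mathbb F_Q^{\ell+1}.
$$

Then |Γ_ℓ(f)| = Q, and every set J of at most h^ℓ such polynomials satisfies

$$
\Big|\bigcup_{f\in J}\Gamma_\ell(f)\Big|\ge \big(Q-(T-1)(h-1)\ell\big)\,|J|.
$$

### 2.2 Parameters

Let r = T(3T+1)(T+2), a constant. We may assume that E ≠ ∅ and N ≥ max(r, 4T²). Put

$$
h=N^{r/T},\qquad m=|V^r|=h^T,\qquad C=2r|E|,\qquad \Lambda=4T^2C^T .
$$

Then 2 ≤ C ≤ N³ and Λ ≤ N^{3T+1}, so

$$
\Lambda^{T+2}\le h. \tag{1}
$$

Let Q be a power of two with Λh/2 ≤ Q ≤ Λh. Since m ≤ Q^T, we can identify the tuples i ∈ V^r with distinct polynomials of degree less than T over 𝔽_Q. This defines Γ_ℓ(i) for ℓ = 1, …, T.

Finally, put

$$
w_\ell=C^{\ell-1},\qquad w=\sum_{\ell=1}^T w_\ell,\qquad D=Qw,\qquad R=(C-1)D+1 .
$$

Summing the geometric series gives

$$
(C-1)\sum_{\ell'<\ell}w_{\ell'}=w_\ell-1,\qquad Cw\le 2(C^T-1)\le\Lambda. \tag{2}
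$$

### 2.3 The network

The arcs called *exit arcs* below have capacity 1. All other arcs have capacity U = h^{2T+4}.

**Testers.** A tester has L = r|E| stages, one for each pair (ν,e) ∈ {1,…,r} × E, in a fixed order. It has nodes p_0, …, p_L and an *entry arc* (s,p_0). If stage j belongs to (ν,e), it has two *gate* nodes b = (ν,e,v), one for each endpoint v of e. Each such gate has three arcs:

- its *in-arc* (p_{j−1}, b);
- the arc (b, p_j);
- its *drain* (b, t).

There are also parallel *exit arcs* (p_L, t), whose number is specified below. A tester has C gates.

The gate (ν,e,v) is *closed* for i = (i_1,…,i_r) ∈ V^r if i_ν = v. Otherwise it is *open* for i. A *through path* has the form s, p_0, b_1, p_1, …, b_L, p_L, t. It *fits* i if all its gates are open for i.

A *box* is a product I_1 × … × I_r of independent sets of G.

**Lemma 4.** The tuples that a given through path fits form a box. Conversely, for every box, some through path fits all its members.

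*Proof.* Given the path, let I_ν be the set of vertices v for which the path uses no gate of the form (ν,·,v). The path fits exactly the members of I_1 × … × I_r. Each I_ν is independent, because stage (ν,e) excludes an endpoint of e.

Conversely, given a box, choose at stage (ν,e) a gate (ν,e,v) with v ∉ I_ν. ∎

**Selectors.** For each i ∈ V^r, create a node σ_i with R parallel *supply arcs* (s,σ_i). To *attach* σ_i to a tester, add one *feed arc* for each gate b of the tester. If b is in stage j, the rule is as follows.

- If b is open for i, add (σ_i, b). Call the path σ_i, b, t a *guard* of i.
- If b is closed for i, add (σ_i, p_{j−1}). Call the path σ_i, p_{j−1}, b, t a *guard* of i.

We count feed arcs as arcs of the tester. Thus every arc is a supply arc or belongs to exactly one tester. The construction has the following property.

> **(G)** In a tester attached to σ_i, the C guards of i are pairwise arc-disjoint. They share no arc with any through path that fits i.

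**Levels.** For each ℓ ∈ {1,…,T} and each z ∈ 𝔽_Q^{ℓ+1}, create w_ℓ testers of *level* ℓ, each with h^{T−ℓ+1} exit arcs. Attach σ_i to these testers exactly when z ∈ Γ_ℓ(i). Every selector is then attached to exactly D testers.

Let M be the total number of testers, and set

$$
k=Rm+M-1 .
$$

The network is acyclic.

**Size.** By (1) and (2), the total number of exit arcs is

$$
Z=\sum_{\ell=1}^T w_\ell\, Q^{\ell+1}h^{T-\ell+1}\le w\,\Lambda^{T+1}h^{T+2}\le h^{T+3}. \tag{3}
$$

We have R ≤ CD ≤ Λ²h ≤ h². So there are at most 2h^{T+2} supply and feed arcs.

Apart from feed and exit arcs, a tester has 3C+1 ≤ h arcs. This is at most its number of exit arcs. Therefore

$$
|A|\le 2h^{T+2}+2Z\le h^{T+4}. \tag{4}
$$

Since T is constant, the construction takes time polynomial in N. The field and the polynomial Φ can be found by exhaustive search.

### 2.4 The NO case

For i ∈ V^r, let S_i consist of

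- all supply arcs of selectors other than σ_i;
- the entry arc of each tester not attached to σ_i;
- in each tester attached to σ_i, the in-arcs of the gates closed for i and the drains of the gates open for i.

Then |S_i| = R(m−1) + (M−D) + CD = k. In particular, k ≤ |A|.

**Lemma 5.** In the NO case, every flow x satisfies min_i val(x,S_i) ≤ h⁴.

*Proof.* Let P be an s–t path that avoids S_i. It uses no selector other than σ_i, and the one tester it enters is attached to σ_i. It cannot visit a gate closed for i, since the in-arc of that gate is deleted and σ_i has no arc to it. The drains of the open gates are deleted. Hence P ends with an exit arc.

Now fix a path P that ends with an exit arc, and consider the set of all i for which P avoids S_i.

- If P uses a selector, this set has at most one element.
- Otherwise P is a through path, and it fits every i in the set.

In both cases the set is contained in a box, by Lemma 4 and because singletons are boxes.

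Draw i from the product distribution π^r. Every box has probability at most N^{(1/T−1)r} = h^{1−T}. The paths ending with exit arcs carry at most Z units in total. By (3),

$$
\mathbb E_i\,\mathrm{val}(x,S_i)\le Z\,h^{1-T}\le h^4 . \qquad ∎
$$

### 2.5 The YES case

**Lemma 6.** In the YES case, some integral flow x satisfies rob(x) ≥ h^{T−1}.

*Proof.* Put Y = h^{T−1}. Products of color classes cover V^r with at most (N^{1/T})^r = h boxes. Let x be the sum of the following flows.

**(a)** In each tester, send Y units along s, p_0, b, t, for one gate b of the first stage.

**(b)** For each i, each supply arc of σ_i, and each guard of i, send Y units along the supply arc followed by the guard.

**(c)** In each tester of level ℓ and for each box of the cover, send h^{T−ℓ} units along through paths that fit all members of the box. Use a different exit arc for each unit.

Part (c) is possible by Lemma 4 and because the tester has h·h^{T−ℓ} exit arcs. The total value of x is at most Y(M + mRCD) + Z ≤ U. So x is feasible.

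Suppose that some attack S has val(x,S) < Y. Then S meets every path used in (a) and (b).

*Step 1: accounting for the budget.* Let J be the set of all i such that some supply arc of σ_i is outside S. Call a tester *active* if it is attached to σ_i for some i ∈ J.

By (a), every tester contains an arc of S. By (b), S meets every guard of every i ∈ J. So, by (G), every active tester contains at least C arcs of S. Call an active tester *intact* if it contains exactly C, and *damaged* otherwise.

Let a be the number of active testers and d the number of damaged testers. Counting the arcs of S gives

$$
k\ge R(m-|J|)+M+(C-1)a+d,
$$

that is,

$$
(C-1)a+d\le R|J|-1. \tag{5}
$$

In particular, J is nonempty. Since |J| ≤ h^T, we can choose ℓ ∈ {1,…,T} with

$$
h^{\ell-1}\le |J|\le h^\ell .
$$

*Step 2: at least |J| testers of level ℓ are intact.* Put Δ = T²h, and let a_{ℓ′} be the number of active testers of level ℓ′. For every ℓ′ ≥ ℓ, Fact B gives

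$$
a_{\ell'}\ge w_{\ell'}(Q-\Delta)|J|.
$$

Consequently,

$$
a_\ell\ge (Qw_\ell-\Delta w)|J|,\qquad
a\ge\Big(D-Q\sum_{\ell'<\ell}w_{\ell'}-\Delta w\Big)|J| .
$$

Insert the second bound in (5). Using R = (C−1)D + 1 and (2), we get

$$
d\le \big(1+Q(w_\ell-1)+(C-1)\Delta w\big)|J| .
$$

The number of intact testers of level ℓ is therefore at least

$$
a_\ell-d\ge (Q-1-C\Delta w)|J|\ge |J| .
$$

For the last inequality, note that Q ≥ Λh/2 = 2ΔC^T. By (2), CΔw ≤ 2Δ(C^T−1) ≤ Q−2.

*Step 3: intact testers deliver flow.* Consider an intact tester of level ℓ, attached to σ_i with i ∈ J. Its C deleted arcs must all lie on the C disjoint guards of i. By (G), all its through paths that fit i survive. Some box of the cover contains i, so at least h^{T−ℓ} units from (c) survive in this tester.

Together with Step 2, this gives val(x,S) ≥ |J|·h^{T−ℓ} ≥ h^{T−1} = Y, a contradiction. ∎

### 2.6 Conclusion

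In the YES case OPT ≥ h^{T−1}, even for integral flows. In the NO case OPT ≤ h⁴. By (4) and T ≥ 9/ε,

$$
k^{1-\varepsilon}\le |A|^{1-\varepsilon}\le h^{(T+4)(1-\varepsilon)}<h^{T-5}.
$$

An approximation of OPT within this ratio therefore distinguishes the two cases.

Suppose instead that an algorithm returns a flow x with rob(x) ≥ OPT/|A|^{1−ε}. We do not need to evaluate rob(x). We compute min_i val(x,S_i) in polynomial time. This number exceeds h⁴ in the YES case, and by Lemma 5 it is at most h⁴ in the NO case. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

MRF is a linear program with 2^{O(|A|)} variables and constraints, so the decision problem is in EXP. We prove hardness through an intermediate problem.

**Clique Demand.** The input is a graph H = (W,E), an integer r ≥ 4, a vertex v* ∈ W, and a nonempty list of *chains*. A chain is a nonempty sequence of nonempty subsets of W∖{v*}, called its *layers*. All layers of all chains are pairwise disjoint. Their elements are called *options*. A *transversal* of a chain consists of one option from each of its layers.

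The question is whether there are weights μ(ξ) ≥ 0 on the transversals, with total at most 1 for each chain, such that

$$
\sum_{\xi\subseteq K}\mu(\xi)\ge 1\qquad\text{for every $r$-clique $K$ of $H$ containing $v^*$.} \tag{6}
$$

The sum ranges over the transversals of all chains.

### 3.1 Clique Demand is EXP-hard

Fix a deterministic one-tape machine that runs in exponential time, and an input.

**Step 1: a sparse covering program.** Consider the standard computation tableau. Its first row and its outer columns are prescribed. Every other cell is a fixed function φ of the three cells above it. A designated cell c* holds the symbol `rej` exactly when the machine rejects.

Introduce a Boolean variable X_{c,a} for each cell c and symbol a. By padding, the number of variables is 2^p, where p ≥ 15 is polynomial in the input length and at least that length. Encode the literals by the strings in {0,1}^{p+1}. Let 𝒞 consist of the following sets of literals:

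1. {X, ¬X}, for every variable X;
2. {X_{c,a}}, whenever cell c is prescribed to hold a;
3. {¬X_{c₁,a₁}, ¬X_{c₂,a₂}, ¬X_{c₃,a₃}, X_{c,φ(a₁,a₂,a₃)}}, for every other cell c, the cells c₁, c₂, c₃ above it, and all symbols a₁, a₂, a₃;
4. {¬X_{c*,rej}}.

Each set has at most four elements, and membership in 𝒞 can be tested in polynomial time.

**Claim 7.** The machine accepts if and only if there are nonnegative weights ν on the literals, with total at most 1, such that ν(Z) ≥ 2^{−p} for all Z ∈ 𝒞.

*Proof.* If the machine accepts, give weight 2^{−p} to each literal that is true in its tableau.

Conversely, let ν be given. The 2^p sets of type 1 partition the literals, so each has weight exactly 2^{−p}. We show by induction over the rows that ν(¬X_{c,a}) = 0 whenever cell c holds a. Consider the set of type 2 or 3 that derives the content of c. Its negative literals, if any, have weight zero by induction. Hence ν(X_{c,a}) ≥ 2^{−p}, and so ν(¬X_{c,a}) = 0.

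If the machine rejected, the set of type 4 would have weight zero. ∎

**Step 2: replacing literals by transversals.** Let I_1, …, I_L be all 16-element subsets of {1,…,p+1}. The *main chain* has the layers

$$
O_j=\{j\}\times\{0,1\}^{I_j},\qquad j=1,\dots,L .
$$

Its size is polynomial. A literal z determines the transversal ξ(z) = {(j, z|_{I_j}) : 1 ≤ j ≤ L}. For Z ∈ 𝒞, put O(Z) = ⋃_{z∈Z} ξ(z).

Most transversals do not come from a literal. The next claim shows that they give no advantage.

**Claim 8.** For every transversal ξ of the main chain, there is a literal z(ξ) that lies in every Z ∈ 𝒞 with ξ ⊆ O(Z).

*Proof.* If there is no such Z, take any literal. Otherwise fix one such set Z_0, and suppose that none of its elements works. Then for each z ∈ Z_0 there is a set Z_z ∈ 𝒞 with ξ ⊆ O(Z_z) and z ∉ Z_z.

There are at most 16 pairs (z,z′) with z ∈ Z_0 and z′ ∈ Z_z. For each pair, choose a coordinate in which z and z′ differ. Some I_j contains all the chosen coordinates.

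Since ξ ⊆ O(Z_0), the option of ξ in layer j is (j, z|_{I_j}) for some z ∈ Z_0. Since ξ ⊆ O(Z_z), it also equals (j, z′|_{I_j}) for some z′ ∈ Z_z. This contradicts the choice of I_j. ∎

We can transport weights along z ↦ ξ(z) in one direction and along ξ ↦ z(ξ) in the other. So the machine accepts if and only if the main chain has weights μ_0 ≥ 0, with total at most 1, such that

$$
\sum_{\xi\subseteq O(Z)}\mu_0(\xi)\ge 2^{-p}\qquad\text{for all }Z\in\mathcal C. \tag{7}
$$

**Step 3: removing the small number.** For j = 1, …, p, add a chain with j layers of two new options each. It has 2^j transversals. Write μ_j for its weights, and require

$$
\sum_{\xi\subseteq O(Z)}\mu_0(\xi)+\sum_{j=1}^p\mu_j(\eta_j)\ge 1 \tag{8}
$$

for all Z ∈ 𝒞 and all choices of one transversal η_j from each new chain.

The smallest weight in chain j is at most 2^{−j}, with equality for uniform weights. Also 2^{−1} + … + 2^{−p} = 1 − 2^{−p}. Hence (8) implies (7), and every solution of (7) extends to a solution of (8).

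**Step 4: indexing the constraints by cliques.** Construct in polynomial time a Boolean circuit of fan-in at most two. Its input encodes four literals, with repetitions allowed, and transversals η_1, …, η_p. Let Z be the set of the four literals. The circuit has the following distinct output wires:

- an acceptance wire, which is 1 exactly when Z ∈ 𝒞;
- for each option o, a wire ω_o, which is 1 exactly when o ∈ O(Z) ∪ η_1 ∪ … ∪ η_p.

The vertices of H are partial assignments to the wires, arranged in groups. Each wire has a group consisting of its two values, except that the group of the acceptance wire contains only the value 1. That vertex is v*. Each gate has a group consisting of the rows of its truth table.

Join two vertices if they lie in different groups and agree on their common wires. Let r be the number of groups. Identify the option o with the vertex "ω_o = 1".

An r-clique contains exactly one vertex from each group. So the r-cliques correspond to the accepting evaluations of the circuit, and all of them contain v*. The options in such a clique are exactly O(Z) ∪ η_1 ∪ … ∪ η_p. Thus (6) is the system (8), and Clique Demand is EXP-hard.

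### 3.2 From Clique Demand to MRF

**Private cliques.** For each option v, add two disjoint sets of r−1 new vertices to H. Make each set form an r-clique with v, and add no other edges. Call these the *private cliques* of v. The r-cliques containing v* do not change. Moreover:

> **(P)** A private clique of v contains no other option. For every edge e at v, some private clique of v does not contain both ends of e.

From now on, H = (W,E) denotes the enlarged graph. Put

$$
n=|W|,\qquad k=n-r+\binom r2+1,\qquad \beta=3k,\qquad \Omega=n\beta .
$$

**The network.** Let f and g be two new symbols. The nodes are s and t, a node d for each d ∈ E ∪ {f,g}, two nodes v⁻ and v⁺ for each v ∈ W, and a node q_c for each chain c. In the table, [·] is 1 if the condition holds and 0 otherwise.

| Type | Arc | Capacity |
|---|---|---|
| key | a_d = (s,d), for d ∈ E ∪ {f,g} | Ω+4 |
| key | a_v = (v⁻,v⁺), for v ∈ W | Ω+4 |
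| base | (e,v⁻), for v ∈ e ∈ E | β |
| base | (g,v⁻), for v = v* | 1 |
| base | (e,t), for e ∈ E | Ω+1−2β |
| base | (f,t) and (g,t) | Ω |
| base | (s,v⁻), for v ∈ W | Ω+3−β·deg(v)−[v = v*] |
| start | (f,q_c), for each chain c | 1 |
| link | (q_c,v⁻), for v in the first layer of c | 1 |
| link | (v⁺,w⁻), for w in the layer following that of v | 1 |
| exit | (v⁺,t), for v ∈ W | Ω+3+[v is in a last layer] |

The network is acyclic. All capacities are positive integers of polynomially bounded value.

The base and start arcs are exactly the arcs leaving the node set {s} ∪ E ∪ {f,g}, and no arc enters this set. So every s–t path contains exactly one base or start arc.

Every non-key arc leaves a node whose only incoming arc is a key arc, or enters a node whose only outgoing arc is a key arc. Deleting that key arc instead destroys at least the same paths. There are at least k key arcs, because H contains an r-clique. It therefore suffices to consider attacks that consist of exactly k key arcs.

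**The base flow.** For a base arc b, define the path P_b as follows. It takes the unique path from s to the tail of b, and then b. If the head of b is v⁻, it continues along a_v and (v⁺,t). Every s–t path through b contains all the key arcs of P_b.

The *base flow* y sends u_b units along P_b for every base arc b. Its loads are

- Ω+3 on each a_v, and on each exit arc;
- Ω+1 on each a_e with e ∈ E, and on a_g;
- Ω on a_f.

For an r-clique K and d ∈ {f,g}, define

$$
S(K,d)=\{a_v:v\in W\setminus K\}\cup\{a_e:e\in E,\ e\subseteq K\}\cup\{a_d\}.
$$

This attack has exactly k arcs. Writing |y| for the total value of y, put

$$
\lambda=k\Omega+3(n-r)+\binom r2,\qquad B=|y|-\lambda .
$$

**Lemma 9.** For every r-clique K,

$$
\mathrm{val}(y,S(K,f))=B,\qquad \mathrm{val}(y,S(K,g))=B-[v^*\in K].
$$

Every other set S of k key arcs has val(y,S) ≥ B.

*Proof.* Each P_b contains at most two key arcs. So the destroyed flow equals the sum of the loads of the deleted arcs, minus the flow on the paths that are hit twice.

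For S(K,f), the loads sum to λ and no path is hit twice. For S(K,g), the loads sum to λ+1. The only path that can be hit twice is the one through a_g and a_{v*}. It carries one unit, and it is hit twice exactly when v* ∉ K. This proves the two equalities.

Now let S be any set of k key arcs. Put K = {v ∈ W : a_v ∉ S}. Let α be the number of arcs a_e in S with e ∈ E, and let γ = |S ∩ {a_f,a_g}|. Since |S| = k,

$$
\alpha+\gamma=\binom r2+1+|K|-r. \tag{9}
$$

Suppose that a_e ∈ S for some edge e ⊄ K. Then a path carrying β units is hit twice. The loss is at most k(Ω+3) − β = kΩ ≤ λ, as required.

We may therefore assume that $\alpha\le\binom{|K|}2$. If |K| ≤ r−1, then convexity and r ≥ 4 give

$$
\binom{|K|}2-|K|\le\binom{r-1}2-(r-1)\le\binom r2-r-2 .
$$

This contradicts (9), because γ ≤ 2. Hence |K| = r+j with j ≥ 0.

By (9), the loads of the arcs in S sum to at most

$$
k\Omega+3(n-r-j)+\alpha+1=\lambda+2-2j-\gamma .
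$$

This is at most λ unless j = 0 and γ ≤ 1. In that case, (9) forces $\alpha=\binom r2$ and γ = 1. Then K is an r-clique, and S is S(K,f) or S(K,g). ∎

For a transversal ξ of a chain c, with options v_1, …, v_L in layer order, let R_ξ be the path

$$
s,\ f,\ q_c,\ v_1^-,\ v_1^+,\ \dots,\ v_L^-,\ v_L^+,\ t .
$$

It avoids S(K,g) exactly when ξ ⊆ K.

**Lemma 10.** If μ solves the Clique Demand instance, then OPT ≥ B. Conversely, if rob(x) ≥ B, then μ(ξ) = x_{R_ξ} solves the Clique Demand instance.

*Proof.* Given μ, add μ(ξ) units on each path R_ξ to y. The resulting flow is feasible. By Lemma 9, y alone retains at least B under every attack on k key arcs, except the attacks S(K,g) with v* ∈ K. Under those attacks y retains B−1, and by (6) the added paths retain at least 1. Hence OPT ≥ B.

Conversely, suppose that rob(x) ≥ B. Let S be a set of key arcs and b a base arc. If S meets P_b, then no flow of x through b survives. Otherwise at most u_b units through b survive. Summing over b gives

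$$
\text{surviving flow of $x$ through base arcs}\ \le\ \mathrm{val}(y,S). \tag{10}
$$

Apply this to S = S(K,f), for any r-clique K. This attack destroys all paths through start arcs. We have val(x,S) ≥ B = val(y,S), so (10) holds with equality, term by term. In other words:

> **(E)** If P_b avoids S(K,f), then the base arc b is saturated by paths of x that avoid S(K,f).

Let v be an option that is not in the last layer of its chain, and let b be a base arc entering v⁻. Since v ≠ v*, the arc b is (s,v⁻) or (e,v⁻) for an edge e at v. By (P), there is a private clique K of v such that P_b avoids S(K,f).

This attack deletes a_w for every option w in the next layer. So by (E), the arc b carries u_b units of x, all of which leave through (v⁺,t).

The capacities of the base arcs entering v⁻ sum to Ω+3, which is the capacity of (v⁺,t). Thus this exit arc is saturated by paths through base arcs, and no flow through a start arc can use it.

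It follows that every flow-carrying path through a start arc traverses its whole chain, and so equals R_ξ for some transversal ξ. Put μ(ξ) = x_{R_ξ}. Start arcs have capacity 1, so each chain has total weight at most 1.

Finally, let K be an r-clique containing v*. By (10) and Lemma 9,

$$
B\le \mathrm{val}(x,S(K,g))\le B-1+\sum_{\xi\subseteq K}\mu(\xi).
$$

This is (6). ∎

Lemma 10 proves EXP-hardness for acyclic networks with polynomially bounded integer capacities.

To obtain an elementary instance, we use a transformation from [5]. Replace each arc of capacity u by an arc of capacity U = Ω+4 followed by u parallel unit arcs. Deleting the first arc is at least as damaging as deleting any of the unit arcs, so OPT is unchanged. This proves Theorem 2. ∎

### 3.3 Proof of Corollary 3

By the time hierarchy theorem, some language in EXP cannot be decided in time O(2^n). Our reduction maps its inputs of length n to instances of length O(n^a), for a constant a. Part 1 follows for any c < 1/a.

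For part 2, apply the reduction to a machine that accepts every input, omitting the final change of capacities. Every optimal flow x has rob(x) ≥ B. By Lemma 10 and Step 3, its values on the paths R_ξ of the main chain satisfy (7).

So each of the 2^p sets O({X,¬X}) contains a transversal of positive weight. By Claim 8, no transversal is contained in two of these sets. Hence x uses at least 2^p paths, while the instance has length polynomial in p. ∎

## 4. Remaining questions

Both theorems take k as part of the input. For fixed k ≥ 2 the decision problem is NP-complete [11], and our results do not decide whether it has a polynomial-time approximation scheme. Theorem 1 leaves a factor k^{o(1)} between the lower bound and the algorithm of [2]. The approximability of *deterministic* network flow interdiction [4] is also not settled here, because Lemma 5 uses a distribution over attacks.

## References

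1. Y. P. Aneja, R. Chandrasekaran, K. P. K. Nair. Maximizing residual flow under an arc destruction. *Networks* 38 (2001).
2. D. Bertsimas, E. Nasrabadi, J. B. Orlin. On the power of randomization in network interdiction. *Operations Research Letters* 44 (2016). arXiv:1312.3478.
3. D. Bertsimas, E. Nasrabadi, S. Stiller. Robust and adaptive network flows. *Operations Research* 61 (2013).
4. S. R. Chestnut, R. Zenklusen. Hardness and approximation for network flow interdiction. *Networks* 69 (2017). arXiv:1511.02486.
5. Y. Disser, J. Matuschke. The complexity of computing a robust flow. *Operations Research Letters* 48 (2020). arXiv:1704.08241.
6. D. Dobkin, R. J. Lipton, S. Reiss. Linear programming is log-space hard for P. *Information Processing Letters* 8 (1979).
7. U. Feige, J. Kilian. Zero knowledge and the chromatic number. *Journal of Computer and System Sciences* 57 (1998).
8. J. Feigenbaum, D. Koller, P. Shor. A game-theoretic classification of interactive complexity classes. *Proc. Structure in Complexity Theory* (1995).
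9. V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *Journal of the ACM* 56 (2009).
10. L. Lovász. On the ratio of optimal integral and fractional covers. *Discrete Mathematics* 13 (1975).
11. J. Matuschke. Stronger hardness for Maximum Robust Flow and Randomized Network Interdiction. arXiv:2511.06505 (2025).
12. J. Matuschke, S. T. McCormick, G. Oriolo, B. Peis, M. Skutella. Protection of flows under targeted attacks. arXiv:1601.03603 (2016).
13. R. K. Wood. Deterministic network interdiction. *Mathematical and Computer Modelling* 17 (1993).
14. D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing* 3 (2007).
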